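\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clly}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\C}{\mathcal C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Int}{int}

\title{Uniqueness and $C^r$ generic robustness of the attractor near a sectional hyperbolic attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Morales proved that the attractors obtained by perturbing a singular hyperbolic attractor of a three-dimensional flow are singular. Their number is therefore bounded by the number of singularities. We show that the optimal bound is one, in every dimension and for every $C^1$ small perturbation. For each $1\le r\le\infty$, a $C^r$ open and dense set of perturbations has exactly one attractor, which is singular and $C^1$ robust. Exceptional perturbations may have none. More generally, $C^r$ open and densely, a sectional hyperbolic attracting set contains finitely many robust attractors whose basins are dense. This was known for $r=1$. The main tool is a $C^r$ connecting lemma for pseudo-orbits in sectional hyperbolic attracting sets.
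\end{abstract}

\section{Introduction}

Singular hyperbolic attractors need not be robust, so one asks what is left of them after a perturbation. Morales \cite{mo} proved that, in dimension three, every attractor which appears is singular. He deduced that there are no more attractors than singularities. The first statement was extended to nonwandering attracting sets in \cite{ams} and to higher dimensions in \cite{lo1}. A non-explicit bound for arbitrary sectional hyperbolic sets is given in \cite{lo2}. Carballo and Morales \cite{cm} proved that three-dimensional singular hyperbolic attractors with a single singularity persist as chain transitive Lyapunov stable sets. These results leave two questions. Can an attractor really break into several ones? Does any attractor survive? Here we answer both.

We first fix the terminology. Let $M$ be a closed manifold of dimension at least three. Let $\X^r(M)$, $r\in\{1,2,\dots,\infty\}$, be the space of $C^r$ vector fields with the $C^r$ topology. The flow of $X$ is written $X_t$. An {\em isolating block} is an open set $U$ with smooth boundary along which $X$ points strictly inwards. The set $\bigcap_{t>0}X_t(U)$ is then called {\em attracting}. An attracting set has arbitrarily small isolating blocks. An {\em attractor} is an attracting set which is {\em transitive}, that is, the $\omega$-limit set of one of its points. It is {\em $C^1$ robust} if, for one of its isolating blocks $U$, the set $\bigcap_{t>0}Y_t(U)$ is transitive for all $Y$ that are $C^1$ close to $X$. A set is {\em singular} if it contains a singularity. The {\em homoclinic class} of a hyperbolic periodic orbit is the closure of its transverse homoclinic points. It is a transitive set.

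A compact invariant set is {\em sectional hyperbolic} \cite{mm} if its singularities are hyperbolic and it carries a continuous invariant dominated splitting $E^s\oplus E^c$, of constant dimensions, with the following properties: $E^s$ is uniformly contracted, $\dim E^c\ge2$, and the area of every $2$-plane in $E^c$ is uniformly exponentially expanded. For singular sets in dimension three this is the singular hyperbolicity of \cite{mo}. The continuation of a hyperbolic singularity or periodic orbit $\gamma$ is written $\gamma_Y$.

Our first result concerns all small perturbations.

\begin{maintheorem}\label{thA}
Let $\Lambda$ be a singular, sectional hyperbolic attractor of $X\in\X^1(M)$. There are an isolating block $U$ of $\Lambda$, a $C^1$ neighborhood $\U$ of $X$, a periodic orbit $O\subset\Lambda$ and a singularity $\sigma\in\Lambda$ such that, for every $Y\in\U$, the set $H_Y=\Cl W^u(O_Y)$ has the following properties.
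\begin{enumerate}
\item $H_Y$ is the homoclinic class of $O_Y$ and contains $\sigma_Y$. Moreover $H_X=\Lambda$, and $H_Y\to\Lambda$ in the Hausdorff metric as $Y\to X$.
\item $W^s(O_Y)$ and $W^s(\sigma_Y)$ are dense in $U$, and $\omega_Y(x)=H_Y$ for all $x$ in a residual subset of $U$.
\item Every attractor of $Y$ in $U$ is equal to $H_Y$.
\end{enumerate}
\end{maintheorem}

Existence is more delicate. Crovisier and Yang \cite{cy} proved that, for a $C^1$ open and dense set of vector fields, every sectional hyperbolic Lyapunov stable chain recurrence class is a robust attractor. Their proof rests on the $C^1$ connecting lemmas. For $r>1$ the closest results we know are three-dimensional and assume a single singularity. They are the generic spectral decomposition of attracting sets with dense periodic orbits \cite{mp}, and the $C^r$ connecting lemma for geometric Lorenz attractors \cite{stw}. Our main result holds for every $r$, in every dimension, with any number of singularities, and without transitivity.

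\begin{maintheorem}\label{thB}
Let $\Lambda$ be a sectional hyperbolic attracting set of $X\in\X^1(M)$. There are an isolating block $U$ of $\Lambda$, a $C^1$ neighborhood $\U$ of $X$ and a $C^1$ open set $\mathcal O\subset\U$ such that:
\begin{enumerate}
\item $\mathcal O\cap\X^r(M)$ is $C^r$ dense in $\U\cap\X^r(M)$ for every $1\le r\le\infty$.
\item Every $Y\in\mathcal O$ has finitely many attractors in $U$. Each of them is $C^1$ robust and is a homoclinic class. The union of their basins is dense in $U$.
\end{enumerate}
\end{maintheorem}

We give three applications. The first is the optimal form of the bound in \cite{mo}.

\begin{clly}\label{c1}
Let $\Lambda$ be a singular, sectional hyperbolic attractor of $X\in\X^r(M)$. There is a neighborhood $U$ of $\Lambda$ in which every vector field $C^1$ close to $X$ has at most one attractor. For a $C^r$ open and dense set of vector fields near $X$ there is exactly one. It is singular and $C^1$ robust, and its basin is dense in $U$.
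\end{clly}

The restriction to an open and dense set cannot be removed, as Proposition \ref{ex} shows. The second application is global.

\begin{clly}\label{c2}
For every $1\le r\le\infty$ there is an open and dense subset of $\X^r(M)$ in which all sectional hyperbolic attractors are $C^1$ robust.
\end{clly}

The third removes the hypothesis, made in \cite{mo}, that the singularity is unique.

\begin{clly}\label{c3}
Every singular, sectional hyperbolic attractor of $X\in\X^1(M)$ contains a singularity $\sigma$ such that $\sigma_Y$ is non isolated in the nonwandering set of $Y$, for all $Y$ that are $C^1$ close to $X$.
\end{clly}

Let us outline the proofs. The basic estimate says that the distance to an invariant union of strong stable leaves, multiplied by the speed of the flow, grows exponentially along orbits. It is obtained in neighborhoods whose size is proportional to the speed, an idea due to Liao (see \cite{gy}). It replaces the growth lemmas for center-unstable discs of Crovisier and Yang \cite{cy} and Araujo \cite{ar}. Theorem \ref{thA} follows by adapting their arguments. In particular Proposition \ref{dense}(2) is due to Araujo, and we include a short proof. The fact that $\Lambda$ is a homoclinic class was known in dimension three \cite{apu} and $C^1$ open and densely \cite{cy}, and a $C^2$ version is quoted in \cite{ar}.

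The main new ingredient is the connecting lemma, Theorem \ref{conn}. To prove it we push the unstable manifolds of the singularities a distance $\eta$ along the weak stable direction. The push has fixed support, so it is $C^\infty$ small. Orbits which pass a singularity on one side gain a margin of order $\eta$. Orbits which pass on the other side have been expanded so much that they can afford to lose $\eta$. Absorbing the errors of a pseudo-orbit in a shift of parameter is an idea used for geometric Lorenz attractors by Kiriki and Soma \cite{ks}. The final passage from a generic property to a robust one follows \cite[Section 3]{cy}.

\section{Preliminaries}

In Sections 2 to 5, $\Lambda$ is a sectional hyperbolic attracting set of $X$. The following facts are standard \cite{hps,am,cy}. There are an isolating block $U$ of $\Lambda$ and a bounded $C^1$ neighborhood $\U$ of $X$ such that the following holds for $Y\in\U$.

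\begin{description}
\item[(P1)] $U$ is an isolating block for $Y$, and $\Lambda_Y=\bigcap_{t>0}Y_t(U)$ is sectional hyperbolic, with $Y(x)\in E^c_x$ on $\Lambda_Y$. Its non singular compact invariant subsets are hyperbolic. The unstable manifolds of its periodic orbits lie in $\Lambda_Y$ and are tangent to $E^c$. The set $\Sing(Y)$ of singularities in $U$ is the continuation of $\Sing(X)$.
\item[(P2)] The basin of $\Lambda_Y$ has an invariant strong stable foliation $W^{ss}$, tangent to a continuous extension of $E^s$. Near $\Cl U$ the local leaves $W^{ss}_{loc}(x)$ have uniform size, are exponentially contracted, and depend continuously on $(x,Y)$ in the $C^1$ topology.
\item[(P3)] There is a continuous field of open cones $\C$ over $\Cl U$, around an extension of $E^c$. It does not depend on $Y$, contains $E^c$ over $\Lambda_Y$, and makes an angle bounded from below with $E^s$. For large $t$, $DY_t$ maps $\C$ into a fixed narrower cone field and expands the area of the $2$-planes in $\C$ at a uniform exponential rate. Every vector outside $E^s$ eventually enters $\C$.
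\end{description}

We shall shrink $\U$ finitely many times without changing its name.

The {\em class} of a point $x$ in the basin is $\bigcup_{t\in\mathbb R}W^{ss}(Y_t(x))$. A set is {\em saturated} if it is a union of classes. We write $\Sat(G)$ for the union of the classes meeting $G$. Let $G$ be an open subset of $U$, or the unstable manifold of a periodic orbit. Then (P2) and transversality give:

\begin{description}
\item[(P4)] $\Sat(G)$ is open. A compact subset of $\Sat(G)$ remains in the corresponding set for all $C^1$ nearby vector fields.
\end{description}

Let $\sigma\in\Sing(Y)$. Since $Y$ is tangent to $E^s$ along $W^{ss}(\sigma)$, we have
\begin{equation}\label{ss}
\Lambda_Y\cap W^{ss}(\sigma)=\{\sigma\}.
\end{equation}
By sectional expansion, $E^c_\sigma$ has at most one contracting direction. If it has none, then $W^s(\sigma)=W^{ss}(\sigma)$. If it has one, $\sigma$ is {\em Lorenz-like}. In that case $W^s(\sigma)\setminus W^{ss}(\sigma)$ has two components, which we call the {\em sides} of $\sigma$. Inside a side the leaves have codimension one and are transverse to the flow, so each side is a single class. The stable manifold of a periodic orbit is also a single class. We call {\em targets} the sides of the singularities in $U$ and the stable manifolds of the periodic orbits in $U$.

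Let $O$ be a periodic orbit, and let $\gamma$ be a periodic orbit or a singularity. Any intersection of $W^u(O)$ with $W^s(\gamma)$ is transverse, hence persistent. If there is one, the inclination lemma gives
\begin{equation}\label{incl}
W^s(O)\subset \Cl W^s(\gamma),\qquad W^u(\gamma)\subset\Cl W^u(O).
\end{equation}

We fix a large $T>1$, specified in the next two proofs, and put $f=Y_T$. A point $x\in U$ is {\em admissible} if $Y(x)\ne0$ and $Y(x)\in\C_x$. Regular points of $\Lambda_Y$ are admissible, and $f$ preserves admissibility.

\begin{lemma}\label{step}
There is $\beta>0$ with the following property. Let $Y\in\U$, let $x$ be admissible and put $y=f(x)$. There is a continuous map $h_x$, defined on the closed ball of center $y$ and radius $\beta|Y(y)|$, such that $Y_t(h_x(z))\in W^{ss}(z)$ for some $t\in[T-1,T+1]$ and
\[
|Y(x)|\,d(x,h_x(z))\le\tfrac12\,|Y(y)|\,d(y,z).
\]
\end{lemma}

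\begin{proof}
Let $C_0$ be a large constant depending only on the angle between $\C$ and $E^s$. Take $T$ so large that $Df$ multiplies the area of the planes in $\C$ by at least $2C_0$.

Choose a subspace $L$ in $\C_x$, of dimension $\dim E^c$, containing $Y(x)$. Let $N$ be the orthogonal complement of $Y(x)$ in $L$. Each $w\in L'=Df(L)$ is uniquely written as $w=sY(y)/|Y(y)|+Df(v)$ with $v\in N$. Define
\[
\Psi(w)=Y_{s/|Y(y)|}\big(f(\exp_xv)\big).
\]
The linear maps $w\mapsto s$ and $w\mapsto v$ are bounded in terms of $T$. Hence on the ball $|w|\le C_0\beta|Y(y)|$ we have $s/|Y(y)|=O(\beta)$ and $d(\Psi(w),y)=O(\beta|Y(y)|)$. As $Y$ is uniformly Lipschitz, $\partial_s\Psi=Y(\Psi)/|Y(y)|$ differs from $Y(y)/|Y(y)|$ by $O(\beta)$. So, if $\beta$ and $\U$ are small, the derivative of $\exp_y^{-1}\circ\Psi$ on this ball is as close as we wish to the inclusion $L'\subset T_yM$. In the same chart, the local leaves near $y$ are graphs over $E^s_y$ with slope as small as we wish.

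We have $T_yM=L'\oplus E^s_y$, with angle bounded from below. By the contraction principle, for $d(y,z)\le\beta|Y(y)|$ there is a unique $w$ in the ball such that $\Psi(w)$ lies on the graph through $z$. It depends continuously on $z$, and $|w|\le C_0d(y,z)$. Put $h_x(z)=\exp_xv$. Then
\[
|Y(x)|\,|v|=|v\wedge Y(x)|\le\frac{|Df(v)\wedge Y(y)|}{2C_0}=\frac{|w\wedge Y(y)|}{2C_0}\le\frac12|Y(y)|\,d(y,z).\qedhere
\]
\end{proof}

Let $Z$ be a nonempty saturated set and put $F(x)=|Y(x)|\,d(x,Z)$. Since $h_x$ preserves classes, $F(f(x))\ge\min\{2F(x),\beta|Y(f(x))|^2\}$ for admissible $x$. We iterate this, and use that the maps $Y_t$, $|t|\le T$, are uniformly Lipschitz. We obtain $c_0>0$ such that
\begin{equation}\label{F}
F(Y_t(x))\ge c_0\min\Big\{2^{t/T}F(x),\ \min_{0\le s\le t}|Y(Y_s(x))|^2\Big\}
\end{equation}
for all $Y\in\U$, all such $Z$, all admissible $x$ and all $t\ge0$.

Next we control the last term in (\ref{F}). For a small $\ell>0$, call a point {\em far} if its distance to $\Sing(Y)$ is at least $\ell$. Let $R_Y$ be the set of far points of the form $f(x)$ with $x$ admissible. All points within a uniform distance of $R_Y$ are admissible. We write $W^s(\Sing)$ for the union of the stable manifolds of the singularities in $U$.

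\begin{lemma}\label{detour}
For a suitable $\ell$ the following holds. Given $n,K\ge1$ there is $\e_0>0$ such that, for $Y\in\U$, $x\in R_Y$ and $0<\e\le\e_0$, there are an admissible point $x'$ and an integer $m\ge n$ with
\[
d(x,x')\le\e,\qquad f^m(x')\in R_Y,\qquad |Y(Y_s(x'))|^2\ge K\e\quad(0\le s\le mT).
\]
If $d(x,W^s(\Sing))\ge\e$, one can take $x'=x$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Sing(X)$. Sectional expansion gives $0<\kappa<\mu$ such that the eigenvalues on $E^c_\sigma$ have real part larger than $-\kappa$, and the unstable ones have real part larger than $\mu$. In a chart at $\sigma$, let $\xi$ be the distance to $W^s_{loc}(\sigma_Y)$, measured along the unstable coordinate direction. Take $T$ large, and then $\ell$ and $\U$ small. For $z\in B(\sigma_Y,\ell)$ we then have
\[
\xi(f(z))\ge e^{\mu T}\xi(z),\qquad\text{and}\qquad |Y(f(z))|\ge e^{-\kappa T}|Y(z)|\ \text{ if $z$ is admissible}.
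\]
Also, $f(B(\sigma_Y,\ell))$ misses the balls around the other singularities.

Below, $c$ denotes positive constants depending on $n$ but not on $\e$, $x$ or $Y$. The speed is at least $c$ during the first $nT$ units of time of any orbit starting near $R_Y$. If $f^n(x)$ is far, take $x'=x$ and $m=n$.

Otherwise $f^n(x)$ lies in some ball $B(\sigma_Y,\ell)$. As $f^{-n}$ is uniformly Lipschitz, there is $x'$ with $d(x,x')\le\e$ and $\xi(f^n(x'))\ge c\e$. The point $x'=x$ will do if $d(x,W^s(\Sing))\ge\e$. Let $m\ge n$ be the first integer for which $f^m(x')$ is far. For $0\le k\le m-n$,
\[
|Y(f^{n+k}(x'))|\ge c\max\{e^{-\kappa Tk},e^{\mu Tk}\e\}\ge c\,\e^{a},\qquad a=\frac{\kappa}{\kappa+\mu}<\frac12 .
\]
The same bound holds at intermediate times, with another $c$. Since $2a<1$, we have $c^2\e^{2a}\ge K\e$ for small $\e$.
\end{proof}

\section{Proof of Theorem \ref{thA}}

The first three statements of this section do not use transitivity.

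\begin{prop}\label{dense}
There is $\delta>0$ such that, for every $Y\in\U$:
\begin{enumerate}
\item A saturated set which is $\delta$-dense in $U$ is dense in $U$.
\item The union of the stable manifolds of the periodic orbits in $U$ is dense in $U$.
\item If $x\in U$ and $\omega(x)$ is singular, then $x\in\Cl W^s(\Sing)$.
\end{enumerate}
\end{prop}

\begin{proof}
A point of $U\setminus W^s(\Sing)$ has infinitely many far iterates. It also satisfies $Y(x)\notin E^s_x$, since otherwise its speed would decay exponentially. So it has an iterate in $R_Y$. As $W^s(\Sing)$ is meager, we obtain:

\smallskip
\noindent$(*)$ {\em If a saturated set $Z$ is not dense in $U$, then $R_Y\not\subset\Cl Z$.}
\smallskip

Let $b\ge1$ be such that $b^{-1}\le|Y|\le b$ within distance $\ell/2$ of $R_Y$. Fix $n$ and $K$ with $2^n,K\ge4b^2/c_0$, $2^n\ge3b^2$ and $\beta K\ge3b$. Take $\e_0\le\ell/2$ as in Lemma \ref{detour}. In the notation of that lemma, (\ref{F}) gives, for saturated $Z$,
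\begin{equation}\label{four}
d(x',Z)\ge\e\quad\Longrightarrow\quad d(f^m(x'),Z)\ge4\e .
\end{equation}

(1) Put $\delta=2\e_0$. Suppose $x\in R_Y$ and $0<d(x,Z)\le\delta$. Applying (\ref{four}) with $\e=d(x,Z)/2$ gives a point of $R_Y$ at least twice as far from $Z$. Starting from $(*)$ and repeating, we find a point of $U$ at distance more than $\delta$ from $Z$.

(2) Fix $x_0\in R_Y$ and a small $\e>0$. Use Lemma \ref{detour} repeatedly to define $x_{j+1}=f^{m_j}(x_j')$. Let
\[
g_j=h_{x_j'}\circ h_{f(x_j')}\circ\dots\circ h_{f^{m_j-1}(x_j')}.
\]
Along this orbit segment we have $3b\e\le\beta|Y|^2$. So Lemma \ref{step} shows that $g_j$ is defined on the closed ball $\bar B(x_{j+1},3\e)$. It maps this ball into $\bar B(x_j',3b^22^{-n}\e)\subset\bar B(x_j,2\e)$.

Choose $i<j$ with $d(x_i,x_j)\le\e$. Then $g_i\circ\dots\circ g_{j-1}$ maps $\bar B(x_j,3\e)$ into itself, so it has a fixed point $y\in\bar B(x_i,2\e)$. Thus $Y_t(y)\in W^{ss}(y)$ for some $t>0$. The distances along this leaf between consecutive points $Y_{kt}(y)$ decay exponentially. Hence these points converge to some $p\in W^{ss}(y)$ with $Y_t(p)=p$. As $y$ is admissible, $Y(y)\notin E^s_y$, so $p$ is not a singularity. Therefore $p$ is periodic. The point $g_0\circ\dots\circ g_{i-1}(y)$ lies in the class of $p$, within $2\e$ of $x_0$. Since $\e$ is arbitrary, $(*)$ gives the result.

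(3) Suppose $x\notin\Cl Z$, where $Z=W^s(\Sing)$. We may assume $x\in R_Y$. Fix $\e\le\min\{\e_0,d(x,Z)\}$. By (\ref{four}) we can apply Lemma \ref{detour} indefinitely with $x'=x$. So $|Y|^2\ge K\e$ along the whole forward orbit, and $\omega(x)$ is non singular.
\end{proof}

\begin{lemma}\label{skel}
Every $Y\in\U$ has periodic orbits $O_1,\dots,O_k$ in $U$ such that:
\begin{enumerate}
\item $\bigcup_iW^s(O_i)$ is dense in $U$, and so is its continuation for every vector field $C^1$ close to $Y$.
\item $W^u(O_i)\cap W^s(O_j)=\emptyset$ for $i\ne j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{dense}(2), finitely many stable manifolds have a $\delta$-dense union. By Proposition \ref{dense}(1) this union is dense. Take a minimal finite family with dense union. Then (2) follows from (\ref{incl}). Compact parts of these manifolds are $\delta/2$-dense in $U$, and their continuations are $\delta$-dense. Proposition \ref{dense}(1) now gives (1).
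\end{proof}

\begin{lemma}\label{hom}
If $W^s(O)$ is dense in a neighborhood of $W^u(O)$, then $\Cl W^u(O)$ is the homoclinic class of $O$.
\end{lemma}

\begin{proof}
The local leaves through a nonempty open subset $D$ of $W^u(O)$ cover an open set which meets $W^s(O)$. As $W^s(O)$ is saturated, it meets $D$. The intersection is transverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Let $x\in\Lambda$ satisfy $\omega_X(x)=\Lambda$, and apply Lemma \ref{skel} to $X$. Each set $\Sat(W^u(O_i))$ is open, invariant and meets $\Lambda$, so it contains $x$. Their intersection therefore meets some $W^s(O_j)$. Then $W^s(O_j)$ meets every $W^u(O_i)$, and so $k=1$. Write $O=O_1$. Since $x$ is asymptotic to an orbit in $W^u(O)$, we have $\Lambda=\Cl W^u(O)$.

By Proposition \ref{dense}(3), $x\in\Cl W^s(\Sing)$. Hence $\Sat(W^u(O))$ meets $W^s(\sigma)$ for some $\sigma\in\Lambda$, and so does $W^u(O)$.

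Shrink $\U$ so that, for $Y\in\U$, the manifold $W^s(O_Y)$ is dense in $U$ and $W^u(O_Y)$ meets $W^s(\sigma_Y)$. By (\ref{incl}), $\sigma_Y\in H_Y$ and $W^s(\sigma_Y)$ is dense in $U$. By Lemma \ref{hom}, $H_Y$ is the homoclinic class of $O_Y$. The set $H_Y$ is lower semicontinuous in $Y$, while $\Lambda_Y\supset H_Y$ is upper semicontinuous. Both are equal to $\Lambda$ at $X$. This proves (1).

The open set $\Sat(W^u(O_Y))$ contains $W^s(O_Y)$, so it is dense in $U$. Its points satisfy $\omega_Y(x)\subset H_Y$. Now let $G$ be an open set meeting $W^u(O_Y)$ and let $n\ge1$. The points whose orbit visits $G$ after time $n$ form an open set. By the inclination lemma, the closure of this set contains $W^s(O_Y)$, hence $U$. Taking $G$ in a countable basis, we get $\omega_Y(x)\supset H_Y$ for residual $x$. This proves (2).

Finally, let $A\subset U$ be an attractor of $Y$. Its basin is open, so $H_Y\subset A$ by (2). A dense orbit of $A$ then enters $\Sat(W^u(O_Y))$, and so $A\subset H_Y$. This proves (3).
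\end{proof}

\section{A connecting lemma}

Fix $1\le r\le\infty$ and put $\U^r=\U\cap\X^r(M)$. For $x\in\Lambda_Y$, let $Q(x)$ be the intersection of all attracting sets containing $\omega(x)$. This is the set of points that can be reached from $\omega(x)$ by arbitrarily fine pseudo-orbits \cite{co}, but we shall use only the definition. Finite intersections of attracting sets are attracting. So every neighborhood of $Q(x)$ contains an attracting set which contains $\omega(x)$.

\begin{thm}\label{conn}
For $Y$ in a residual subset of $\U^r$ the following holds. If $x\in\Lambda_Y$ is a regular point and $Q(x)$ meets a target $Z$, then $x\in\Cl Z$.
\end{thm}

We deduce this from a perturbation statement.

\begin{prop}\label{pert}
Let $\V\subset\U^r$ be a nonempty $C^r$ open set on which a target $Z_0$ has a continuation. Let $G\subset U$ be open, and let $B\subset G$ be a compact set containing no singularity of any field in $\V$. Suppose that $Z_0\cap G=\emptyset$ for every field in $\V$. Then some $Y\in\V$ satisfies $Q(x)\cap Z_0=\emptyset$ for all $x\in B\cap\Lambda_Y$.
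\end{prop}

\begin{proof}[Proof of Theorem \ref{conn}]
Every target $Z_0$ has a compact {\em core}, varying continuously with $Y$, such that a compact invariant subset of $\Lambda_Y$ meets $Z_0$ if and only if it meets the core. For $W^s(P)$ take $P$. For a side of $\sigma$, take a small sphere around $\sigma$ in $W^s(\sigma)$ and keep the closed half lying in that side. This works because of (\ref{ss}).

Given $\V,Z_0,G,B$, consider the following two conditions on $Y\in\V$:
\begin{enumerate}
\item[(i)] $Z_0$ meets $G$.
\item[(ii)] $Q(x)\cap Z_0=\emptyset$ for all $x\in B\cap\Lambda_Y$.
\end{enumerate}
Condition (i) is open. Under (ii), compactness gives an attracting set in $\Lambda_Y$ which misses the core and whose basin contains $B\cap\Lambda_Y$. This persists under perturbation, so (ii) is open too. Applying Proposition \ref{pert} to the open subsets of $\V$, we see that (i) or (ii) holds on an open and dense subset of $\V$.

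All periodic orbits in $U$ are hyperbolic and $\X^r(M)$ is second countable. So countably many continuations $(\V,Z_0)$, with $\V$ arbitrarily small, account for all targets of all fields in $\U^r$. Let $B\subset G$ run over a countable basis of concentric balls, and apply Baire's theorem. If $Y$ is in the resulting residual set and $Q(x)$ meets $Z$, then $Z$ meets arbitrarily small balls $G$ containing $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pert}]
Call a side {\em reached} if it meets $G$. This is an open condition and there are finitely many sides. After shrinking $\V$ we may therefore assume that the same sides are reached for all fields in $\V$. Let $\Sigma$ be the set of singularities having a reached side. Let $Z$ be the union of $Z_0$ and of all unreached sides. It is saturated, and
\begin{equation}\label{miss}
Z\cap\Sat(G)=\emptyset\quad\text{for every field in }\V .
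\end{equation}

\medskip
\noindent{\bf Step 1.} {\em For every $C^\infty$ field in $\V$ and every $\sigma\in\Sigma$, we have $W^u(\sigma)\cap Z=\emptyset$.}

Suppose $y\in W^u(\sigma)\cap Z$, and take $w\in G$ in a side of $\sigma$. By the inclination lemma there are orbit segments going from points $w_n\to w$ to points $y_n\to y$. They accumulate only on the forward orbit of $w$, on $\sigma$, and on the backward orbit of $y$. By (\ref{miss}), $y$ is not on the orbit of $w$. Moreover $\alpha(y)=\{\sigma\}$, and $\omega(y)$ is a singularity or a periodic orbit.

Hence there is a flow box around $y$ which the orbit of $y$ crosses only once, and which the $n$-th segment, for large $n$, meets only at its end. A perturbation supported in this box, tending to zero in the $C^\infty$ topology as $n\to\infty$, steers the orbit of $w_n$ into that of $y$. Then $w_n\in Z\cap G$, contradicting (\ref{miss}).

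\medskip
\noindent{\bf Step 2. Coordinates.}
Choose a $C^\infty$ field $Y\in\V$ whose singularities in $U$ are non resonant. We shall prove the conclusion for this $Y$. By Sternberg's theorem \cite{st}, near each singularity $\sigma$ there are smooth coordinates $(x^s,x^w,x^u)$ in which $Y$ is linear. They correspond to the strong stable, weak stable and unstable eigenspaces. The real coordinate $x^w$ is absent if $\sigma$ is not Lorenz-like.

We use adapted Euclidean norms. Thus $|x^s|$ decreases and $|x^u|$ increases. In the Lorenz-like case $\dot x^w=-\kappa x^w$, the ratio $|x^s|/|x^w|$ decreases, and $|x^u|$ grows at an exponential rate at least $\mu>\kappa$. The local sides are $\{x^u=0,\ \pm x^w>0\}$. If $\sigma\in\Sigma$, we orient $x^w$ so that the positive side is reached.

Let $\|x\|=\max\{|x^s|,|x^w|,|x^u|\}$ and $D_\sigma=\{\|x\|\le1\}$. Rescale the coordinates so that the boxes $3D_\sigma$ are very small. They are then disjoint and miss $B$. They also miss $P$ if $Z_0=W^s(P)$. Furthermore:

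\begin{enumerate}
\item[(a)] For all fields $C^1$ close to $Y$, the local leaf of a point of $D_\sigma$ contains a $1$-Lipschitz graph over $\{|x^s|\le1\}$.
\item[(b)] On $\Lambda_Y\cap D_\sigma$ we have $|x^s|\le|x^w|/4$, and $x^s=0$ if $\sigma$ is not Lorenz-like.
\end{enumerate}

Item (a) follows from (P2). For (b), note that on $\Lambda_Y\cap D_\sigma$ the vector $Y(x)\in E^c_x$ is almost parallel to $\{x^s=0\}$. This forces $|x^s|\le1/4$. So an orbit of $\Lambda_Y$ can enter $D_\sigma$ only if $\sigma$ is Lorenz-like, and only at a point with $|x^w|=1$. From then on $|x^s|/|x^w|$ decreases. The points of $D_\sigma$ whose backward orbit stays in $D_\sigma$ have $x^s=x^w=0$. This proves (b).

\medskip
\noindent{\bf Step 3. The perturbation.}
We use three parameters, chosen in this order: a large $K$, a small $\rho$, and a small $\eta\le\rho/4$. The letter $c$ denotes positive constants independent of all three.

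For $\sigma\in\Sigma$ define the {\em window}
\[
E_\sigma=\{|x^u|=1/2,\ |x^s|<\rho,\ |x^w|<\rho\}.
\]
Fix $\tau>0$, independent of the parameters, such that the tube $Y_{[0,\tau]}(E_\sigma)$ lies in $\Int D_\sigma$. In the coordinates $(x,t)\mapsto Y_t(x)$ of the tube, put
\[
Y'=\frac{\partial}{\partial t}-\eta\,\chi(t)\,\psi(x)\frac{\partial}{\partial x^w}.
\]
Here $\chi\ge0$ is smooth, is supported in $(\tau/2,\tau)$ and has integral one. The smooth function $0\le\psi\le1$ has compact support in $E_\sigma$ and equals $1$ where $|x^s|,|x^w|\le\rho/2$. Put $Y'=Y$ outside the tubes. For fixed $\rho$ we have $Y'\to Y$ in the $C^\infty$ topology as $\eta\to0$. So $Y'\in\V$. Let $Z'$ denote the set $Z$ for $Y'$. It contains the local unreached sides, which are the same for $Y$ and $Y'$.

For $x\in E_\sigma$, let $x^*$ be the image of $x$ under the time $\eta$ map of $\psi\,\partial/\partial x^w$. Then
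\[
Y_\tau(x)=Y'_\tau(x^*).
\]
The point $x^*$ is obtained from $x$ by increasing $x^w$ by at most $\eta$. The increase is exactly $\eta$ if $|x^s|,|x^w|\le\rho/4$.

The $Y$-orbit of $x\in E_\sigma$ reaches $\{|x^u|=2\}$ in bounded time, at a point $\hat x$. This point lies on the $Y'$-orbit of $x^*$. Call $x$ {\em good} if $Z'$ has no point $z$ with $\|z-x^*\|<\eta/4$. As $Z'$ is $Y'$-invariant, there is $c_1>0$, independent of the parameters, such that $d(\hat x,Z')\ge2c_1\eta$ for every good $x$. Put $\e=c_1\eta$ and
\begin{align*}
\Gamma&=\Big\{x\in\Lambda_Y\setminus\bigcup_\sigma D_\sigma:\ d(x,Z')>\e\Big\},\\
\Gamma_0&=\Big\{x\in\Lambda_Y\setminus\bigcup_\sigma\Int 2D_\sigma:\ d(x,Z')\ge2\e\Big\},
\end{align*}
where the unions run over all singularities in $U$. The set $\Gamma$ is open in $\Lambda_Y$, and $\Gamma_0$ is a compact subset of $\Gamma$. If $x\in E_\sigma\cap\Lambda_Y$ is good, then $\hat x\in\Gamma_0$.

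\medskip
\noindent{\bf Step 4.} {\em Let $x\in E_\sigma\cap\Lambda_Y$. If $x^w\ge0$, or if both sides of $\sigma$ are reached, then $x$ is good.}

Let $\|z-x^*\|<\eta/4$. By (a), the $Y'$-leaf of $z$ contains a point $\bar z=(0,w,v)$ with $\|\bar z-z\|\le|z^s|$. In particular $|w|\le4\rho$ and $\big||v|-1/2\big|\le4\rho$. It suffices to prove $\bar z\notin Z'$.

For small $\rho$, the backward $Y'$-orbit of $\bar z$ is given by the linear flow as long as it stays in $D_\sigma$. If $w=0$, then $\bar z\in W^u_{Y'}(\sigma)$, and $\bar z\notin Z'$ by Step 1.

Suppose that $w\ne0$ has the sign of a reached side. Then the backward orbit arrives at a point $(0,\pm1,v')$, where $v'\to0$ as $\rho\to0$. The point $(0,\pm1,0)$ lies in that side, hence in $\Sat(G)$ for $Y$. By (P4), a fixed neighborhood of it lies in $\Sat(G)$ for all fields close to $Y$. So $\bar z\notin Z'$ by (\ref{miss}). This settles the case in which both sides are reached.

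It remains to check that $w>0$ when $x^w\ge0$. Let $h$ be the weak stable coordinate of $x^*$. By (b) and the description of $x^*$, we have $h\ge\max\{x^w,\eta\}$. Thus
\[
z^w\ge\tfrac34h,\qquad |z^s|\le\tfrac14x^w+\tfrac14\eta\le\tfrac12h .
\]
Hence $w\ge z^w-|z^s|>0$.

\medskip
\noindent{\bf Step 5.} {\em If $x\in\Gamma$, then either $x$ lies in a reached side of $Y$, or $Y_t(x)\in\Gamma_0$ for some $t\ge\tau$.}

Let $t_1\in(0,\infty]$ be the first time at which the $Y$-orbit of $x$ meets a window. Up to time $t_1$ this orbit is also a $Y'$-orbit, and $x$ is admissible for $Y'$. So we can apply (\ref{F}) to $Y'$ and $Z'$, with $F(x)\ge c\e$. We distinguish two cases.

\smallskip
{\em Case I: $|Y|^2>K\e$ along the orbit during $[0,t_1)$.} For finite $t\le t_1$, (\ref{F}) gives
\[
d(Y_t(x),Z')\ge c\,\e\min\{2^{t/T},K\}.
\]
If $t_1=\infty$, the orbit does not converge to a singularity. So it lies outside the boxes $2D_\sigma$ at arbitrarily large times. If $K$ is large, it is then in $\Gamma_0$.

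If $t_1<\infty$, the orbit has gone from $|x^w|=1$ to $|x^w|<\rho$ inside a box. Hence $t_1\ge\kappa^{-1}\log(1/\rho)$, and $2^{t_1/T}\ge K$ for small $\rho$. The distance in the chart from $Y_{t_1}(x)$ to $Z'$ is then at least $cK\eta$. This exceeds $2\eta$ if $K$ is large. So $Y_{t_1}(x)$ is good, and the orbit enters $\Gamma_0$.

\smallskip
{\em Case II: there is a first time $t_*<t_1$ at which $|Y|^2=K\e$.} For small $\eta$, the point $Y_{t_*}(x)$ lies in a box $D_\sigma$ and has norm less than $\rho$. Let $y$ be the point at which the orbit last entered $D_\sigma$. Then $|y^w|=1$, and $d(y,Z')\ge c\e$ by (\ref{F}).

Suppose that the side containing $(y^s,y^w,0)$ is unreached. Then this point is in $Z'$, so $|y^u|\ge c\e$. While the orbit of $y$ stays in $D_\sigma$ we get
\[
|Y(Y_t(y))|\ge c\max\{e^{-\kappa t},e^{\mu t}\e\}\ge c\,\e^{a},\qquad a=\frac{\kappa}{\kappa+\mu}<\frac12 .
\]
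For small $\eta$ this contradicts $|Y|^2=K\e$.

So that side is reached, and $\sigma\in\Sigma$. If $y^u=0$, then $x$ lies in this side. Otherwise the orbit goes on to meet $E_\sigma$, at a point where $x^w$ has the sign of a reached side. This point is good by Step 4, and the orbit enters $\Gamma_0$.

\medskip
\noindent{\bf Step 6. Conclusion.}
From now on all orbits are $Y$-orbits. By Step 4, every orbit in $W^u(\sigma)\setminus\{\sigma\}$, $\sigma\in\Sigma$, meets $\Gamma_0\subset\Gamma$. Since $\Gamma$ is open in $\Lambda_Y$, compactness gives:

\smallskip
\noindent$(**)$ {\em An orbit of $\Lambda_Y$ which passes close enough to $\sigma\in\Sigma$ and then leaves $D_\sigma$ meets $\Gamma$.}
\smallskip

Let $N$ be the set of points of $\Lambda_Y$ whose orbit meets $\Gamma$ or converges in the future to a point of $\Sigma$. It is invariant, and it is open in $\Lambda_Y$ by $(**)$. By Step 5, the $\omega$-limit set of each point of $N$ meets the compact set $\Gamma_0\cup\Sigma\subset N$.

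It follows that $N$ is the basin of an attracting set $A$ of the flow restricted to $\Lambda_Y$. Indeed, let $C\subset N$ be a compact neighborhood of $\Gamma_0\cup\Sigma$ in $\Lambda_Y$. By compactness there is $t_0$ such that each point of $C$ returns to $C$ at some time in $[1,t_0]$. Then $Y_{[0,t_0]}(C)$ is a compact, positively invariant subset of $N$. It absorbs each compact subset of $N$ in bounded time. We take for $A$ its maximal invariant subset. As $\Lambda_Y$ is attracting, $A$ is also an attracting set in $M$ \cite{co}.

Since $Z'$ misses $G$, we have $B\cap\Lambda_Y\subset\Gamma$ for small $\eta$. Hence $Q(x)\subset A$ for all $x\in B\cap\Lambda_Y$. It remains to prove that $A\cap Z_0=\emptyset$.

If $Z_0=W^s(P)$, then $P$ is also an orbit of $Y'$ and $P\subset Z'$. So $P$ misses $\Gamma$, and hence misses $N$. Therefore $A\cap W^s(P)=\emptyset$.

If $Z_0$ is a side, suppose $z\in A\cap Z_0$. The compact invariant set $\alpha(z)\subset N$ meets $\Gamma_0\cup\Sigma$. So the orbit of $z$ meets $\Gamma$, either directly or by $(**)$. By Step 5, this orbit lies in a reached side or visits $\Gamma_0$ at arbitrarily large times. Both are impossible, since $Z_0$ is an unreached side.
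\end{proof}

\section{Proof of Theorem \ref{thB}}

Let $Y\in\U^r$ belong to the residual set of Theorem \ref{conn}. Let $O\subset U$ be a periodic orbit. Write $Q=Q(x)$ for $x\in O$, and $S=\Sat(W^u(O))$. By Theorem \ref{conn}, a target which meets $Q$ accumulates on $O$. It therefore meets the open set $S$. As a target is a single class,
\begin{equation}\label{gen}
\text{every target which meets $Q$ is contained in $S$.}
\end{equation}

\begin{lemma}\label{inS}
All regular points of $Q$ belong to $S$. For each singularity $\sigma\in Q$, the manifold $W^u(O)$ meets $W^s(\sigma)$.
\end{lemma}

\begin{proof}
Suppose that $x$ is a regular point of the compact invariant set $Q\setminus S$. If $\omega(x)$ contains a singularity $\sigma$, then the closure of the orbit of $x$ meets $W^s(\sigma)\setminus\{\sigma\}$. By (\ref{ss}) it meets a side, which contradicts (\ref{gen}).

So $\omega(x)$ is non singular, hence hyperbolic. Take a recurrent point $y\in\omega(x)$. The Anosov closing lemma gives a periodic orbit $P$ which stays close to $\omega(x)$ and passes close to $y$. Then $W^u(y)$ meets $W^s(P)$, and $W^u(P)$ meets the class of $y$ transversely. An attracting set containing $y$ contains $W^u(y)$, so $P\subset Q$. By (\ref{gen}), $W^u(O)$ meets $W^s(P)$. By the inclination lemma it then meets the class of $y$. This contradicts $y\notin S$.

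Now let $\sigma\in Q$. By (\ref{ss}) and (\ref{gen}), it suffices to show that $Q$ meets $W^s(\sigma)\setminus\{\sigma\}$. Suppose it does not. Then some attracting set $A\supset O$ misses a small sphere around $\sigma$ in $W^s(\sigma)$. Near $\sigma$ the set $A$ is then contained in $W^u_{loc}(\sigma)$, so $\{\sigma\}$ is a repeller for the flow on $A$. Its dual $A\setminus W^u(\sigma)$ is an attracting set which contains $O$ but not $\sigma$. This contradicts $\sigma\in Q$.
\end{proof}

\begin{lemma}\label{rob}
Every neighborhood of $Q$ contains an isolating block $V\supset Q$ such that $\bigcap_{t>0}Y'_t(V)=\Cl W^u(O_{Y'})$ for all $Y'$ that are $C^1$ close to $Y$.
\end{lemma}

\begin{proof}
Let $B_0$ be a union of small open balls around the singularities in $Q$. We take them so small that, for all fields close to $Y$, a backward orbit which stays in $B_0$ converges to a singularity. By Lemma \ref{inS}, $S\cup B_0$ is a neighborhood of $Q$. Choose an isolating block $V\supset Q$ inside the given neighborhood, with $\Cl V\subset S\cup B_0$.

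Let $Y'$ be close to $Y$. By (P4), we have $\Cl V\setminus B_0\subset\Sat(W^u(O_{Y'}))$. Also $W^u(O_{Y'})$ still meets the stable manifold of each singularity in $B_0$.

Take $x\in\bigcap_{t>0}Y'_t(V)$. If its backward orbit eventually stays in $B_0$, then $x$ lies in the unstable manifold of one of these singularities. So $x\in\Cl W^u(O_{Y'})$ by (\ref{incl}).

Otherwise $\alpha(x)$ meets $\Sat(W^u(O_{Y'}))$. It then contains a point whose local leaf crosses $W^u(O_{Y'})$. Hence $W^{ss}_{loc}(Y'_{-t}(x))$ meets $W^u(O_{Y'})$ for arbitrarily large $t$. Since the leaves are contracted, again $x\in\Cl W^u(O_{Y'})$.

The reverse inclusion holds because an attracting set containing $O_{Y'}$ contains its unstable manifold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Let $\mathcal O$ be the $C^1$ interior of the set of fields in $\U$ which satisfy the conclusion of item (2). It suffices to show that, for each $r$, it contains every $Y$ in the residual set of Theorem \ref{conn}.

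Take $O_1,\dots,O_k$ as in Lemma \ref{skel}, and let $Q_i$ be the set $Q$ associated to $O_i$. By (\ref{gen}) and Lemma \ref{skel}(2), $Q_i$ misses $O_j$ for $j\neq i$. Lemma \ref{rob} gives isolating blocks $V_i\subset U$ whose closures miss $O_j$ for $j\ne i$, and such that
\[
A_i(Y'):=\bigcap_{t>0}Y'_t(V_i)=\Cl W^u(O_{i,Y'})
\]
for all $Y'$ that are $C^1$ close to $Y$.

As $V_i$ is positively invariant, it misses $W^s(O_{j,Y'})$ for $j\ne i$. So $W^s(O_{i,Y'})$ is dense in $V_i$, by Lemma \ref{skel}(1). By Lemma \ref{hom}, $A_i(Y')$ is a homoclinic class, hence an attractor. This holds throughout a $C^1$ neighborhood of $Y$, so these attractors are $C^1$ robust.

Their basins contain $\bigcup_iW^s(O_{i,Y'})$, which is dense in $U$. The basin of any attractor of $Y'$ in $U$ therefore meets the basin of some $A_i(Y')$. The two attractors then intersect, and so they coincide. Hence $Y\in\mathcal O$.
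\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{c1}]
Theorem \ref{thA} gives at most one attractor, and shows that it is singular. Theorem \ref{thB} applies to the same block $U$ and gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Non singular sectional hyperbolic attractors are hyperbolic, hence robust. So we need only consider singular ones. The fields whose singularities are all hyperbolic form an open and dense set. We may thus work in an open set of fields whose singularities are the continuations of $\sigma_1,\dots,\sigma_m$.

Let $\mathcal W_j$ be the open set of fields for which $\sigma_j$ lies in a sectional hyperbolic attracting set. An attractor which meets an isolating block is contained in it. So Theorem \ref{thB} gives an open and dense subset of $\mathcal W_j$ on which an attractor containing $\sigma_j$, if there is one, is $C^1$ robust. Add to this subset the complement of $\Cl\mathcal W_j$, and intersect over $j$.
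\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Take $\sigma$ as in Theorem \ref{thA}. Then $\sigma_Y$ is accumulated by $W^u(O_Y)$. This manifold lies in the transitive set $H_Y$, hence in the nonwandering set.
\end{proof}

We close by showing that Corollary \ref{c1} is sharp. The example is taken at the moment when a lacuna opens in the Lorenz attractor, a bifurcation described in \cite{abs}.

\begin{prop}\label{ex}
There is a $C^\infty$ three-dimensional vector field with a singular hyperbolic attractor which is a $C^\infty$ limit of vector fields having no attractor in the block $U$ of Theorem \ref{thA}.
\end{prop}

\begin{proof}
We use the geometric Lorenz construction (see \cite{gw} and \cite[Section 3.3]{ap}). The return map to a square section contracts the vertical segments and induces the map
\[
g(x)=\operatorname{sgn}(x)\,(b|x|^\alpha-a),\qquad x\in[-1,1]\setminus\{0\}.
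\]
Take $a=9/10$. For $\alpha=1$, the equations $g(q)=-q$ and $g(a)=q$ have the nondegenerate solution $b=\sqrt2$, $q=a(\sqrt2-1)$. So they have a nearby solution $(b,q)$ for some $\alpha<1$ close to $1$. Fix these values.

Then $g'\ge b\alpha>1$ and the image of $g$ is $(-a,a)$. The resulting field $X$ has a singular hyperbolic attracting set $\Lambda$, with a single singularity $\sigma$, lying over $[-a,a]$. The map $g^2$ is expanding and sends each component of $(-q,q)\setminus\{0\}$ onto $(-q,q)$. Moreover $[-a,a]$ is the closure of the union of $(-q,q)$ and its image. So $g$ is transitive on $[-a,a]$. Since the vertical segments are contracted, $\Lambda$ is an attractor.

Let $\theta$ be a diffeomorphism $C^\infty$ close to the identity, supported near $a$, with $\tilde a=\theta(a)<a$. A $C^\infty$ small perturbation $Y$ of $X$, supported near an arc of one separatrix of $\sigma$, replaces $g$ by $\tilde g=\theta\circ g$. Put $\tilde q=g(\tilde a)<q$. Then $g(\tilde q)<-q$ and $g^2(\tilde q)<\tilde q$. It follows that
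\[
I=[-a,g(\tilde q)]\cup[-q,\tilde q]\cup[q,\tilde a]
\]
satisfies $\tilde g(I\setminus\{0\})\subset I$. Note that $I$ misses the interval $(g(\tilde q),-q)$.

Suppose that $Y$ has an attractor $A$ in $U$. By Theorem \ref{thA} it contains $\sigma$, and hence $W^u(\sigma)$. We have $\tilde g(0^+)=-a$ and $\tilde g(-a)=-q$. So one separatrix converges to the periodic orbit $P$ lying over $\{-q,q\}$. Thus $A\supset W^u(P)$, and $A$ has points over a whole neighborhood of $-q$. A dense orbit of $A$ must then cross the section over the interior of $I$. All its later crossings lie over $I$. So it cannot accumulate on the points of $A$ lying over $(g(\tilde q),-q)$, a contradiction.
\end{proof}

\end{document}
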